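\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Co}{Corollary}[section]
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Rm}{Remark}[section]
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bp}{\vec{\Phi}}
\newcommand{\bH}{\vec{H}}
\newcommand{\bP}{\vec{P}}
\newcommand{\bX}{\vec{X}}
\newcommand{\io}{\vec{\iota}\,}
\newcommand{\db}{\bar\partial}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent\textbf{Proof.} }
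\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Branch Points and the Willmore Widths\\ of the Space of Immersed Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} {\it We study the min-max values of the Willmore energy attached to the homotopy groups $\pi_k$ of the space of immersions of $S^2$ into $\R^3$, a problem posed by Rivi\`ere. Every class which does not come from rotations is shown to have width at least $12\pi$. Equality holds for all such classes when $k\le3$, and for some class in each of infinitely many further degrees. The value $12\pi$ is never attained, and it is not the energy of an immersed Willmore sphere: almost optimal families arise by opening the branch point of an inverted Enneper surface. In particular, a double eversion can be deformed so that its energy barely exceeds $12\pi$, although a single eversion must reach $16\pi$. In degree $k$, all widths are at most $4\pi(2k+1)$.}

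\medskip
\noindent{\it Math. Class.} 49Q10, 53A05, 53C27, 57R42, 58E05.

\section{Overview}

Let $\cI$ be the space of smooth immersions of $S^2$ into $\R^3$, with the $C^\infty$ topology. The Willmore energy of $\bp\in\cI$ is
\[
W(\bp)\;:=\;\int_{S^2}|\bH|^2\,d\text{vol}_g\:,
\]
where $\bH$ is the mean curvature vector and $g$ the induced metric. Its minimum $4\pi$ is reached on round spheres. Bryant \cite{Br} classified its critical points in $\cI$. Their energies are multiples of $4\pi$, and the values $8\pi$ and $12\pi$ do not occur.

By the theorem of Smale and Hirsch \cite{Sm,Hi}, $\cI$ has the weak homotopy type of $SO(3)\times\Omega^2S^3$. It is connected, so a sphere can be everted. Every eversion has a quadruple point \cite{MB}, and hence reaches the energy $16\pi$ \cite{LY}. Kusner conjectured that this bound is sharp (cf.\ \cite{FSK}). In \cite{Ri}, Rivi\`ere built a min-max theory for $W$. He asked\footnote{Open Problem 6 in the arXiv version of \cite{Ri}.} what it gives for the non-trivial classes of $\pi_k(\cI)$, for arbitrary $k$, and how the indices of the resulting surfaces are related to $k$. Michelat \cite{Mi} obtained upper bounds for the index of such min-max surfaces. The closest results on the topology of the sublevel sets concern their path components. Kuwert and Sch\"atzle \cite{KS} proved that spheres of energy at most $8\pi$ flow to round spheres. M\"ader-Baumdicker and Seidel \cite{MS} showed that $\{W\le\omega\}$ has four components when $8\pi<\omega\le12\pi$. To our knowledge, the min-max value has not been computed for any class of $\pi_k(\cI)$ with $k\ge1$, except for those represented by round spheres.

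\medskip
We fix a conformally parametrized round sphere $\io$ as base point. For $k\ge1$ there holds
\[
\pi_k(\cI,\io)\;=\;\pi_k(SO(3))\oplus\pi_{k+2}(S^3)\:,
\]
where the first summand consists of families of rotations of $\io$. We write $\bar a\in\pi_{k+2}(S^3)$ for the second component of a class $a$. The {\it width} of $a$ is
\[
\beta(a)\;:=\;\inf\;\max_{x\in S^k}W(\bp_x)\:,
\]
the infimum being taken over the continuous based maps $x\mapsto\bp_x$ in the class $a$. Rotations preserve $W$. Thus $\beta(a)$ depends only on $\bar a$, and it equals $4\pi$ when $\bar a=0$. Our main result is the following.

\begin{Th}\label{Th1}
Let $k\ge1$.
\begin{itemize}
\item[(i)] If $a\in\pi_k(\cI,\io)$ and $\bar a\ne0$, then every based family representing $a$ contains an immersion with $W>12\pi$.
\item[(ii)] If $k\in\{1,2,3\}$, then $\beta(a)=12\pi$ for every $a$ with $\bar a\neq0$.
\item[(iii)] If $k\equiv4$ modulo $8$, then $\beta(a)=12\pi$ for some $a\in\pi_k(\cI,\io)$.
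\end{itemize}
\end{Th}

Modulo rotations, $\pi_1(\cI)$ is generated by two consecutive eversions \cite{MB}, so one might have expected the value $16\pi$. Item (iii) shows that the min-max level need not grow with $k$. Indeed, a single branched surface produces all the families in (ii) and (iii).

\medskip
The method has a parallel in the analysis of branch points by Bernard and Rivi\`ere \cite{BR}. They replace the Willmore equation, which degenerates at a branch point, with a system of conservation laws that stays uniformly elliptic there. Weighted estimates then give, at a point of order $\theta_0\ge2$, an expansion of the form
\be\label{spin}
\text{e}^{\lambda}\bH\;=\;\Re\big(\vec C\,(z/|z|)^{\theta_0-1}\big)+\text{o}(1)\:,
\ee
where $\lambda$ is the conformal parameter. The coefficient $\vec C$ is one of the two obstructions to removing the singularity. The parameter we use corresponds to this coefficient. Varying it opens the branch point, and moving it along a small circle produces the generator of $\pi_1$.

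Our surfaces are not critical points, so we need a formulation valid for all conformal immersions. It is provided by the spinor representation \cite{Ko,KuS,Ta1}. With $S^2=\C\cup\{\infty\}$ and $m(z):=(1+|z|^2)^{-1}$, a conformal immersion takes the form
\be\label{weier}
\bp\;=\;\Re\int\vec\phi(\psi)\,dz\:,\qquad\vec\phi(u,v):=\big(u^2-v^2,\;i(u^2+v^2),\;2uv\big)\:,
\ee
where the spinor $\psi=(u,v)$ solves
\be\label{dirac}
\db u\,=\,U\bar v\:,\qquad\db v\,=\,-\,U\bar u\:,\qquad U=m\,V\:,
\ee
for a real function $V$ on $S^2$, called the {\it potential}. This system does not see the degeneracy of the metric: branch points are simply zeros of $\psi$. Deforming a surface through its potential is an established technique, see for instance \cite{CPS}.

The lower bound in Theorem \ref{Th1} rests on a Perron-Frobenius property, for which we know no reference.

\begin{Prop}\label{PF}
Let $V>0$ be continuous on $S^2$. Let $s$ be the least positive number such that (\ref{dirac}) has a non-trivial solution on $S^2$ with the potential $sV$. Then no such solution has a zero.
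\end{Prop}

Equivalently, on a Riemannian two-sphere, the eigenspinors of the first positive Dirac eigenvalue vanish nowhere.

The upper bounds are built from planes. Let $\bP(z):=(x_1,-x_2,0)$ for $z=x_1+ix_2$. Let $\cP$ be the space of smooth immersions of $\C$ into $\R^3$ which agree with $\bP$ outside the unit disk. The tangent frame of $\bp\in\cP$ lifts to a point $\psi_{\bp}$ of $\Omega^2S^3$ (cf.\ Section \ref{frames}). We call $\bp$ {\it symmetric} if $\bp(-z)$ is the image of $\bp(z)$ under the half-turn about the $x_3$-axis.

\begin{Prop}\label{loop}
For every $\eps>0$ there is a loop $t\mapsto\vec\Gamma_t$ of symmetric elements of $\cP$, based at $\bP$, such that $W(\vec\Gamma_t)<8\pi+\eps$ for all $t$, and such that $t\mapsto\psi_{\vec\Gamma_t}$ generates $\pi_1(\Omega^2S^3)=\Z$.
\end{Prop}

\begin{Rm}
The loop turns around Enneper's surface inverted about its center. With $z=|z|\text{e}^{i\varphi}$ and
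$q:=1+3|z|^2(1+\sin^22\varphi)+9|z|^4$, this surface has the data
\be\label{enn}
\begin{gathered}
u_*=\frac{9|z|^4+\frac32|z|^2\big(3+\text{e}^{-4i\varphi}\big)}{q}\:,\qquad
v_*=\frac{3z\,\big(1+3i|z|^2\text{e}^{-2i\varphi}\sin2\varphi\big)}{q}\:,\\
U_*=m\,V_*=\frac{3\,(1+3|z|^2)\cos2\varphi}{q}\:.
\end{gathered}
\ee
It has a planar end at infinity, a branch point of order $\theta_0=3$ at the origin, and energy $8\pi$. The leading term $3\cos2\varphi$ of $U_*$ corresponds to a non-zero $\vec C$ in (\ref{spin}). Potentials of inverted Enneper surfaces were used by Taimanov \cite{Ta2} for a different purpose.
\end{Rm}

The same loop controls all degrees.

\begin{Th}\label{Th2}
For every $k\ge1$ and every $a\in\pi_k(\cI,\io)$, there holds $\beta(a)\le4\pi(2k+1)$.
\end{Th}

In \cite{Ri}, the cost of the eversion is defined within one homotopy class of paths. This restriction is immaterial.

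\begin{Co}
All homotopy classes of eversions have the same min-max value.
\end{Co}

Indeed, any two classes differ by a loop. By Theorem \ref{Th1}, this loop can be chosen below $16\pi$, a level which every eversion reaches.

\medskip
Let us state what is not proved here. All our families are based at $\io$. For $k\ge4$ we do not determine the width of every class, and we do not know whether the widths are unbounded. The cost of a single eversion is not addressed.

\section{Proof of Theorems}

\subsection{Fundamental Results and Reformulation}

Throughout, potentials belong to $L^\infty(S^2,\R)$, so that solutions of (\ref{dirac}) lie in $W^{1,p}_{loc}$ for all $p<\infty$. If $\psi$ is a solution, then
\[
\db\,\vec\phi(\psi)\;=\;2\,U\,\big(u\bar v+v\bar u,\;i(u\bar v-v\bar u),\;|v|^2-|u|^2\big)
\]
is real. Hence $\Re(\vec\phi(\psi)dz)$ is closed, and (\ref{weier}) defines a weakly conformal map $\bp\in W^{2,p}_{loc}$ with $\text{e}^\lambda=|\psi|^2$ and $\text{e}^\lambda|\bH|=2|U|$. When $\psi\not\equiv0$, its energy is
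\[
\cE(V)\;:=\;4\int_\C U^2\,dx\;=\;\int_{S^2}V^2\,d\text{vol}_{S^2}\:.
\]
Conversely, every smooth conformal immersion of $S^2$ arises in this way from a smooth potential and a spinor without zeros, unique up to sign. We take for $\io$ the sphere given by $V=1$ and $\psi_0:=m\,(1,-\bar z)$, with $\io(0)=\vec0$.

The system (\ref{dirac}) reads $(\cD-V)\psi=0$, where
\[
\cD(u,v)\;:=\;m^{-1}\big(-\overline{\db v}\,,\;\overline{\db u}\big)
\]
is the Dirac operator of the unit sphere. It is self-adjoint, with compact resolvent and spectrum $\Z\setminus\{0\}$. It commutes with the action of the quaternions $\HH$ (cf.\ Section \ref{nota}), and we count all dimensions over $\HH$. We label the eigenvalues of $\cD-V$ as
\[
\ldots\le\mu_{-2}(V)\le\mu_{-1}(V)\le\mu_1(V)\le\mu_2(V)\le\ldots\:,
\]
continuously in $V$, with $\mu_{\pm1}(0)=\pm1$. Three properties will be used.
\begin{itemize}
\item[(a)] For a constant $c$, there holds $\mu_j(V+c)=\mu_j(V)-c$.
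\item[(b)] If $V\le V'$ and $V\ne V'$, then $\mu_j(V')<\mu_j(V)$.
\item[(c)] $\mu_j$ is invariant under rotations of $S^2$, and $\mu_j(-V)=-\mu_{-j}(V)$.
\end{itemize}
For (b), note that along the segment from $V$ to $V'$ the eigenvalues are piecewise analytic \cite{Ka}. Their derivative is minus the integral of $V'-V$ against the squared norm of a normalized eigenspinor, whose zeros are isolated by Lemma \ref{carl}. For (c), note that the map $(u,v)\mapsto(u,-v)$ anticommutes with $\cD$.

We shall also use the following consequence of the quaternionic Pl\"ucker formula of Ferus, Leschke, Pedit and Pinkall \cite{FLPP}: for smooth $V$,
\be\label{plucker}
\cE(V)\;\ge\;4\pi\,\big(\dim\ker(\cD-V)\big)^2\:.
\ee

The next lemma is the Li-Yau inequality \cite{LY} at a branch point. The identity in its proof is Simon's \cite{Si}.

\begin{Lma}\label{density}
\begin{itemize}
\item[(i)] If $\cE(V)<12\pi$, then no non-trivial solution of (\ref{dirac}) on $S^2$ has a zero, and $\dim\ker(\cD-V)\le1$.
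\item[(ii)] If a solution of (\ref{dirac}) on $\C$ tends to $(1,0)$ at infinity and has a zero, then $\cE(V)\ge8\pi$.
\end{itemize}
\end{Lma}
\pf Suppose that $\psi(p)=0$, and translate $\bp$ so that $\bp(p)=\vec0$. Consider a point of $\bp^{-1}(\vec0)$ at which $\psi$ vanishes to order $n\ge0$. In a coordinate centered there, Lemma \ref{carl} gives
\[
\bp=\Re\big(\vec A\,z^{\theta}\big)+\text{O}\big(|z|^{\theta+\frac12}\big)\:,\qquad
\nabla\bp=\nabla\,\Re\big(\vec A\,z^{\theta}\big)+\text{O}\big(|z|^{\theta-\frac12}\big)\:,
\]
where $\theta=2n+1$, $\vec A\ne\vec0$ and $\vec A\cdot\vec A=0$. The point is therefore isolated in $\bp^{-1}(\vec0)$, and the flux of $\nabla\log|\bp|$ across small circles about it tends to $2\pi\theta$. At $p$ we have $\theta\ge3$.

Let $\bp^\perp$ be the normal part of $\bp$. Away from $\bp^{-1}(\vec0)$, there holds almost everywhere
\be\label{simon}
\Delta\log|\bp|+2\,U^2\;=\;2\,\text{e}^{2\lambda}\bigg|\frac{\bp^\perp}{|\bp|^2}+\frac{\bH}{2}\bigg|^2\;\ge\;0\:.
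\ee
In case (i), integration over $S^2$ yields $\cE(V)\ge4\pi\sum\theta\ge12\pi$, a contradiction. If the kernel had dimension at least two, evaluation at a point would vanish on some non-trivial solution, which we have just excluded.

In case (ii), Lemma \ref{cauchy} gives $\nabla\bp=\nabla\bP+\text{O}(|z|^{-1}\log|z|)$. The flux at infinity is thus $2\pi$, and $\cE(V)\ge4\pi(\sum\theta-1)\ge8\pi$.\fin

Families of planes are turned into families of spheres as follows.

\begin{Lma}\label{insert}
Let $x\mapsto\bp_x\in\cP$ be a family over $S^k$, based at $\bP$, with $W(\bp_x)\le E$. If $x\mapsto\psi_{\bp_x}$ represents $\bar a$, then $\beta(a)\le4\pi+E$.
\end{Lma}
\pf We have $\io=\bP+\text{O}(|z|^2)$ near the origin. Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Set
\[
\io_s\;:=\;\io+s\,\chi(|z|/r)\,(\bP-\io)\:,\qquad s\in[0,1]\:.
\]
The modification is $\text{O}(r)$ in $C^1$, bounded in $C^2$, and supported in $\{|z|\le2r\}$. For small $r$, the maps $\io_s$ are thus immersions with $W(\io_s)\le4\pi+\text{O}(r^2)$.

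On $\{|z|\le r\}$ we have $\io_1=\bP$, and there we replace $\io_1$ with $r\,\bp_x(z/r)$. The energies add up. The spinor of $\io_1$ gets multiplied by $\psi_{\bp_x}(z/r)\in S^3$, so the new family has second component $\bar a$. We base it at $\io$ using the path $\io_s$, and adjust its first component by a family of rotations. Letting $r$ tend to zero gives the claim.\fin

\subsection{The general case $k\ge1$: the lower bound}

\noindent\textbf{Proof of Proposition \ref{PF}.} We may assume that $s=1$. We first claim that every $W^{1,2}$ section $f$ of the spin bundle satisfies
\[
Q(f)\;:=\;\int_\C\Big(U^{-1}|\db f|^2-U\,|f|^2\Big)\,dx\;\ge\;0\:.
\]
Let $\sigma^2$ be the infimum of $\int U^{-1}|\db f|^2\big/\int U|f|^2$. It is attained, and it is positive because the bundle has no holomorphic section. A minimizer $f$ solves $\partial(U^{-1}\db f)+\sigma^2Uf=0$. If we define $h$ by $\db f=\sigma U\bar h$, with $\sigma>0$, then $(f,h)$ solves (\ref{dirac}) with the potential $\sigma V$. Hence $\sigma\ge1$, which is the claim.

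Suppose now that a solution $\psi=(u,v)\not\equiv0$ has a zero. After rotating the sphere, we may place it at $z=0$. By Lemma \ref{carl}, $u/z$ and $v/z$ are $W^{1,2}$ sections on all of $S^2$. The system (\ref{dirac}) gives
\[
Q(u/z)\;=\;\int_\C U\,\frac{|v|^2-|u|^2}{|z|^2}\,dx\;=\;-\,Q(v/z)\:.
\]
Both numbers must vanish. So $u/z$ minimizes $Q$, and on $\C\setminus\{0\}$ its Euler-Lagrange equation reads
\[
0\;=\;\partial\Big(\frac{\bar v}{z}\Big)+U\,\frac uz\;=\;-\,\frac{\bar v}{z^2}\:.
\]
Thus $v\equiv0$, and then $u\equiv0$ by (\ref{dirac}). This is a contradiction.\fin

\noindent\textbf{Proof of Theorem \ref{Th1}-(i).} Let $x\mapsto\bp_x$ be a based family over $S^k$ with $W(\bp_x)\le12\pi$. We show that its class satisfies $\bar a=0$.

We may assume that each $\bp_x$ is conformal. Indeed, let $\nu_x$ be the Beltrami coefficient of the induced metric. Let $w_{x,t}$ be the diffeomorphism with coefficient $t\nu_x$ which fixes $0$, $1$ and $\infty$. It depends continuously on $(x,t)$ in $C^\infty$ \cite{EE}. Then $\bp_x\circ w_{x,t}^{-1}$ is a based homotopy to a conformal family, and it preserves $W$.

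Call a potential $V$ {\it regular} if $\ker(\cD-V)$ is a quaternionic line spanned by a spinor without zeros. On the set of regular potentials, this line depends continuously on $V$ in $W^{1,p}$, and hence in $C^0$. It thus defines a continuous map into the space $\cS/\HH^*\simeq\Omega^2S^3$ of Section \ref{frames}.

By (\ref{plucker}), the potentials $V_x$ of our immersions are regular, and their lines represent $\bar a$. It therefore suffices to contract the family $V_x$, through regular potentials, to the constant $1$.

For each $x$, exactly one of the numbers $\mu_j(V_x)$ vanishes. By continuity, the index $j$ does not depend on $x$, and it equals $1$ at the base point. So $\mu_1(V_x)=0$ for all $x$. We drop the subscript $x$, and write $V=V_+-V_-$ for the decomposition into positive and negative parts. By (b), $V_+\not\equiv0$.

\medskip
\noindent{\it Step 1: removing the negative part.} For $t\in[0,1]$, consider the function
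\[
s\;\longmapsto\;\mu_1\big(sV_+-(1-t)V_-\big)\:.
\]
By (b), it is strictly decreasing, at least $1$ at $s=0$, and at most $0$ at $s=1$. It has a unique root $s(t)\in(0,1]$. This root is continuous in $(x,t)$, and $s(0)=1$. Set
\[
V^t\;:=\;s(t)\,V_+-(1-t)\,V_-\:.
\]
Either $V^t=V$, or $\cE(V^t)<\cE(V)\le12\pi$. In the second case $V^t$ is regular by Lemma \ref{density}-(i). So $V^t$ is regular for all $t$, and $V^1\ge0$.

\medskip
\noindent{\it Step 2: contracting the non-negative potentials.} For $t\in[0,1]$, put $B^t:=(1-t)V^1+t$. The function $s\mapsto\mu_1(sB^t)$ is strictly decreasing and equals $1$ at $s=0$. It vanishes at $s=1$ when $t=0$, and it is at most $1-st$ when $t>0$. So it has a unique positive root $\tilde s(t)$, continuous in $(x,t)$, and $\tilde s(0)=\tilde s(1)=1$.

Let $t>0$, so that $B^t>0$. For $0\le s<\tilde s(t)$, we have $\mu_{-1}(sB^t)\le-1$ and $\mu_1(sB^t)>0$. Proposition \ref{PF} therefore applies to $\tilde s(t)B^t$, and no non-trivial element of the kernel has a zero. As in Lemma \ref{density}, the kernel then has dimension one. Hence $\tilde s(t)B^t$ is a path of regular potentials from $V^1$ to $1$.

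Both steps leave the potential $1$ fixed, so $\bar a=0$.\fin

\subsection{The case $k=1$: opening the branch point}\label{open}

We prove Proposition \ref{loop}. When $\cD-V$ is injective, Lemma \ref{cauchy} provides a unique solution $\psi_V$ of (\ref{dirac}) on $\C$ which tends to $(1,0)$ at infinity. It is given by
\[
\psi_V\;=\;(I-K_V)^{-1}(1,0)\:,\qquad K_V\psi\;:=\;T\big(mV\,(\bar v,-\bar u)\big)\:,
\]
where $T$ is the Cauchy transform, and it depends smoothly on $V$.

In this section all potentials are {\it even}, that is $V(-z)=V(z)$. By uniqueness, the first component of $\psi_V$ is then even and the second is odd. Hence
\[
\psi_V(0)\;=\;\big(b(V),0\big)\qquad\text{for some }\;b(V)\in\C\:.
\]
Let $\cN$ be the space of continuous maps $(u,v):\C\cup\{\infty\}\to\C^2\setminus\{0\}$ which equal $(1,0)$ at infinity, with $u$ even and $v$ odd. Normalization maps $\cN$ into $\Omega^2S^3$.

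The data (\ref{enn}) are derived in Section \ref{enneper}, where we also show that $\cE(V_*)=8\pi$. One reads from (\ref{enn}) that $V_*$ is bounded and that $V_*(iz)=-V_*(z)$. Moreover $\psi_*:=(u_*,v_*)$ tends to $(1,0)$ at infinity, and
\be\label{ennprop}
u_*=\text{O}(|z|^2)\:,\quad v_*=3z+\text{O}(|z|^3)\:\text{ near }0\:,\qquad\Re(\bar z\,v_*)>0\:\text{ for }z\ne0\:.
\ee

\medskip
\noindent{\it Step 1: the segment from $0$ to $V_*$.} Let $t\in[0,1]$. The symmetry of $V_*$ and (c) give $\mu_j(tV_*)=-\mu_{-j}(tV_*)$. If one eigenvalue vanished, the kernel would have dimension at least two. Lemma \ref{density}-(i) excludes this, since $\cE(tV_*)\le8\pi$.

So $\psi_{tV_*}$ is defined for all $t\in[0,1]$. It equals $(1,0)$ for $t=0$ and $\psi_*$ for $t=1$. By Lemma \ref{density}-(ii), it has no zero when $t<1$. Furthermore $\psi_V$ is defined for all $V$ near $V_*$, and $b(V_*)=0$.

\medskip
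\noindent{\it Step 2: the differential $db$ at $V_*$ is onto $\C$.} We vary the coefficient in (\ref{spin}). For $c\in\C$ and $r>0$ small, define the even potential $h_c$ by
\[
m\,h_c\;:=\;\Re\big(c\,\text{e}^{2i\varphi}\big)\,\mathbf{1}_{\{|z|<r\}}\:.
\]
Let $|c|=1$ and $F:=K_{h_c}\psi_*$. The derivative of $\psi_V$ at $V_*$ in the direction $h_c$ is
\[
(I-K_{V_*})^{-1}F\;=\;F+(I-K_{V_*})^{-1}K_{V_*}F\:.
\]
Since $|\psi_*|\lesssim r$ on $\{|z|<r\}$, we have $|F(z)|\lesssim r^3/(r+|z|)$. It follows that
\[
\|K_{V_*}F\|_{L^\infty}\;\lesssim\;\sup_{z}\int_\C\frac{r^3\,m(w)}{(r+|w|)\,|z-w|}\,dw\;\lesssim\;r^3\log\frac1r\:.
\]
By (\ref{ennprop}), the first component of $F(0)$ is
\[
-\frac1\pi\int_{|w|<r}\Re\big(c\,\text{e}^{2i\varphi}\big)\,\frac{\overline{v_*(w)}}{w}\,dw\;=\;-\frac32\,c\,r^2+\text{O}(r^4)\:.
\]
Hence $db(h_c)=-\frac32cr^2+\text{O}(r^3\log\frac1r)$. For small $r$, the real-linear map $c\mapsto db(h_c)$ is invertible.

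\medskip
\noindent{\it Step 3: $db(V_*)\ne0$.} By Step 2, the set $\{b=0\}$ is near $V_*$ a submanifold of the space of even potentials, with tangent space $\ker db$. On this submanifold $\psi_V(0)=0$, so Lemma \ref{density}-(ii) gives $\cE\ge8\pi=\cE(V_*)$. Thus $d\cE$ vanishes on $\ker db$. On the other hand, the derivative of $\cE$ at $V_*$ in the direction $V_*$ is $16\pi$. So $V_*\notin\ker db$.

We may now choose an even potential $h$ such that $db(V_*)$ and $db(h)$ are independent over $\R$. For $\sigma\in\R^2$ small, put
\[
V_\sigma\;:=\;(1+\sigma_1)V_*+\sigma_2h\:,\qquad\psi_\sigma:=\psi_{V_\sigma}\:,\qquad b_\sigma:=b(V_\sigma)\:.
\]
The map $\sigma\mapsto b_\sigma$ is a local diffeomorphism at the origin. In particular $|b_\sigma|\simeq|\sigma|$.

\medskip
\noindent{\it Step 4: comparison with a model.} Fix a smooth radial function $\chi$ equal to $1$ for $|z|\le\frac12$ and to $0$ for $|z|\ge1$. Set
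\[
\hat\psi_\sigma\;:=\;(u_*+b_\sigma\chi\,,\;v_*)\:.
\]
We claim that, for all small $\sigma\ne0$,
\be\label{rouche}
|\psi_\sigma-\hat\psi_\sigma|\;<\;|\hat\psi_\sigma|\qquad\text{on }\;\C\cup\{\infty\}\:.
\ee
The difference $\psi_\sigma-\psi_*$ is the Cauchy transform of a function bounded by $C|\sigma|\,m$. Its value at the origin is $(b_\sigma,0)$. By (\ref{T}), for $|z|\le\frac12$,
\[
|\psi_\sigma-\hat\psi_\sigma|\;\lesssim\;|\sigma|\,|z|\log\frac1{|z|}\:.
\]
On the same disk $|u_*|\lesssim|v_*|$, whence $|\hat\psi_\sigma|\gtrsim|b_\sigma|\gtrsim|\sigma|$. So (\ref{rouche}) holds on a disk $\{|z|\le r_1\}$ which does not depend on $\sigma$. Outside this disk $|\psi_*|$ is bounded from below, and both $\psi_\sigma$ and $\hat\psi_\sigma$ equal $\psi_*+\text{O}(|\sigma|)$. The claim follows.

\medskip
\noindent{\it Step 5: the loop.} Fix a small $\delta>0$. Consider the loop of potentials which runs along the segment from $0$ to $(1-\delta)V_*$, goes once around the circle $\{V_\sigma:|\sigma|=\delta\}$, and returns along the segment. Its energy is at most $8\pi+\text{O}(\delta)$. By Steps 1 and 4, the corresponding spinors form a based loop $\gamma$ in $\cN$. By (\ref{rouche}), $\gamma$ is freely homotopic in $\cN$ to the loop $\{\hat\psi_\sigma\}_{|\sigma|=\delta}$.

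For $b\ne0$, the elements of $\cN$ with $u(0)=b$ and $\Re(\bar zv)>0$ on $\C\setminus\{0\}$ form a convex set. For $b=b_\sigma$ this set contains $\hat\psi_\sigma$, and $b_\sigma$ winds once around the origin. So $\gamma$ is freely homotopic in $\cN$ to
\[
t\;\longmapsto\;\big(1+(\text{e}^{\pm it}-1)\chi\,,\;z\,m\big)\:,\qquad t\in[0,2\pi]\:.
\]
We attach to both ends the segment $(1,s\,z\,m)$, $s\in[0,1]$, and obtain a based loop $\gamma_0$. This loop has the form
\be\label{radial}
\gamma_0(t)(z)\;=\;\big(f_t(|z|)\,,\;z\,h_t(|z|)\big)\:.
\ee
It meets the ray through $(-1,0)$ only at $z=0$ and $t=\pi$, and it does so transversally. The associated map $G:S^3\to S^3$ therefore has degree $\pm1$. Hence $\gamma_0$ and $\gamma$ generate $\pi_1(\Omega^2S^3)$.

Finally, Lemma \ref{smooth} converts our loop of potentials into a loop $\vec\Gamma$ of symmetric elements of $\cP$. Its energy is below $8\pi+\eps$ if $\delta$ is small, and its spinors are homotopic in $\cN$ to $\gamma$. This proves Proposition \ref{loop}.\fin

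Running through $\vec\Gamma$ several times, in either direction, represents every class of $\pi_1(\Omega^2S^3)$ without raising the energy. Lemma \ref{insert} and Theorem \ref{Th1}-(i) now give Theorem \ref{Th1}-(ii) for $k=1$.

\subsection{The case $k\ge2$}

We begin with $k=2$, where $\pi_2(\Omega^2S^3)=\pi_4(S^3)=\Z_2$. Let $R_\tau$ be the rotation about the $x_3$-axis with $R_\tau\bP(z)=\bP(\text{e}^{i\tau}z)$. Define
\[
(\tau\cdot\bp)(z):=R_\tau\,\bp(\text{e}^{-i\tau}z)\:,\qquad
\big(\tau\cdot(u,v)\big)(z):=\big(u(\text{e}^{-i\tau}z)\,,\;\text{e}^{-i\tau}v(\text{e}^{-i\tau}z)\big)\:.
\]
One checks from (\ref{weier}) that $\psi_{\tau\cdot\bp}=\tau\cdot\psi_{\bp}$. On the symmetric elements of $\cP$, and on $\cN$, these formulas define actions of the circle $\R/\pi\Z$. They fix the base points, and the first one preserves $W$.

For a based loop $\ell$ in either space, the map
\[
[0,\pi]\ni\tau\;\longmapsto\;(\tau\cdot\ell)*\ell^{-1}
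\]
is a closed path of loops. It starts and ends at $\ell*\ell^{-1}$, which contracts within the image of $\ell$. We obtain a based two-sphere $\ell^\sharp$ whose image lies in the union of the orbits of the points of $\ell$. In particular, $W<8\pi+\eps$ on $\vec\Gamma^\sharp$.

The assignment $\ell\mapsto\ell^\sharp$ induces a homomorphism $\pi_1(\cN)\to\pi_2(\Omega^2S^3)=\Z_2$. Indeed, concatenation of loops corresponds to addition of spheres, and the fundamental group acts trivially on $\Z_2$. Such a homomorphism is constant on conjugacy classes. By Step 5 above, the spinors of $\vec\Gamma^\sharp$ thus represent the same class as $\gamma_0^\sharp$.

By (\ref{radial}), the loop $\tau\cdot\gamma_0$ corresponds to the map $\rho_\tau\circ G$, where
\[
\rho_\tau(u,v)\;:=\;(u,\text{e}^{-2i\tau}v)\:.
\]
As $\tau$ runs through $[0,\pi]$, the rotations $\rho_\tau$ describe the generator of $\pi_1(SO(3))$, where $SO(3)\subset SO(4)$ is the stabilizer of $(1,0)$. The $J$-homomorphism $\pi_1(SO(3))\to\pi_4(S^3)$ is an isomorphism, and $G$ is a homotopy equivalence. Hence $\gamma_0^\sharp$ is the generator of $\pi_4(S^3)$. Lemma \ref{insert} and Theorem \ref{Th1}-(i) settle the case $k=2$.

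\medskip
Precomposing a family with a map between spheres does not raise its maximal energy. Let $\eta_n\in\pi_{n+1}(S^n)$ be the Hopf classes, and let $\eta$ be their stable class. For $\zeta\in\pi_k(S^3)$, the family $\vec\Gamma^\sharp\circ\eta_2\circ\zeta$ has energy below $8\pi+\eps$. It represents
\[
\eta_3\circ\eta_4\circ\Sigma^2\zeta\;\in\;\pi_{k+2}(S^3)\:,
\]
which stabilizes to $\eta^2\zeta$. If $\zeta$ is the identity, we obtain the generator of $\pi_5(S^3)=\Z_2$ \cite{To}. This completes the proof of Theorem \ref{Th1}-(ii).

For (iii) we quote the following fact: {\it for every $n\ge0$ there is $\zeta\in\pi_{8n+4}(S^3)$ such that $\eta^2\zeta\ne0$ in the stable stem of degree $8n+3$.} For $n=0$ one takes $\zeta=\eta_3$. In general one takes the periodic elements of Adams \cite{Ad} in the stem $8n+1$, which desuspend to $S^3$ \cite{Cu,Mah}. Together with Lemma \ref{insert} and item (i), this proves Theorem \ref{Th1}-(iii).\fin

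\subsubsection{The upper bound in arbitrary degree}

We prove Theorem \ref{Th2}. Consider disjoint disks $B_{r_i}(p_i)$ inside the unit disk, and elements $\bp_i\in\cP$. On each of these disks, we replace $\bP$ with
\[
\bP(p_i)+r_i\,\bp_i\big((z-p_i)/r_i\big)\:.
\]
The result lies in $\cP$ and has energy $\sum_iW(\bp_i)$. This makes $\cP$ an algebra over the operad of little disks. The map $\bp\mapsto\psi_{\bp}$ is a morphism of algebras from $\cP$ to $\Omega^2S^3$.

Let $C(S^1)$ be the free such algebra on the pointed circle. Its points are finite collections of little disks labelled by points of $S^1$, a disk being erased when its label is the base point. May's approximation theorem \cite{May} states that the natural map $C(S^1)\to\Omega^2\Sigma^2S^1$ is a weak homotopy equivalence.

The loop $\vec\Gamma$ extends to a morphism $C(S^1)\to\cP$. Its composition with $\psi$ is May's map, followed by the double looping of a map $S^3\to S^3$ of degree $\pm1$. It is therefore a weak homotopy equivalence as well.

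Let $F_n\subset C(S^1)$ consist of the collections of at most $n$ disks. Up to homotopy, $F_n$ is obtained from $F_{n-1}$ by attaching a bundle of $n$-cubes of labels along its boundary. The pair $(F_n,F_{n-1})$ is thus $(n-1)$-connected, and $\pi_k(F_k)\to\pi_k(C(S^1))$ is onto. On the image of $F_k$ there holds $W\le k(8\pi+\eps)$. Lemma \ref{insert} gives $\beta(a)\le4\pi+8\pi k$.\fin

\appendix
\renewcommand{\thesection}{\Alph{section}}
\section{Appendix}

\subsection{Notational Conventions}\label{nota}

Vectors of $\R^3$ and $\C^3$ carry an arrow, and the dot product is complex bilinear. We write $\partial=\frac12(\partial_{x_1}-i\partial_{x_2})$ and $\db=\frac12(\partial_{x_1}+i\partial_{x_2})$. In area integrals, $dx$ and $dw$ denote the Lebesgue measure. The symbols $\lesssim$, $\gtrsim$ and $\simeq$ hide constants which are independent of the small parameters.

The {\it spin bundle} is the square root of the canonical bundle of $S^2$. A section given by $f$ in the chart $z$ is given by $izf$ in the chart $1/z$. A {\it spinor} on $S^2$ is a pair of such sections. The system (\ref{dirac}) has the same form in both charts.

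We identify $\HH$ with the algebra of the matrices
\[
\begin{pmatrix}\alpha&\alpha'\\-\bar\alpha'&\bar\alpha\end{pmatrix}\:,\qquad\alpha,\alpha'\in\C\:.
\]
The group $\HH^*$ acts simply transitively on $\C^2\setminus\{0\}$, and it preserves the solutions of (\ref{dirac}). On the surface (\ref{weier}), it acts by rotations and dilations. We identify $S^3\subset\C^2$ with $SU(2)$ through the action on $(1,0)$.

\subsection{Miscellaneous Facts}

\subsubsection{The Spinor of an Immersion}\label{frames}

Let $\bp$ be a $C^1$ immersion, not necessarily conformal. Let $(\vec e_1,\vec e_2)$ be the orthonormal factor in the polar decomposition of $(\partial_{x_1}\bp,\partial_{x_2}\bp)$. The equation
\[
\vec\phi(\psi_{\bp})\;=\;\vec e_1-i\,\vec e_2
\]
determines a unit spinor $\psi_{\bp}$, up to a global sign. For a conformal immersion it is the normalization of the spinor in (\ref{weier}). For $\bp\in\cP$ we fix the sign by requiring that $\psi_{\bp}=(1,0)$ outside the unit disk, and we obtain a point of $\Omega^2S^3$.

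Let $\cS$ be the space of continuous spinors on $S^2$ without zeros. Each of them has the form $g\,\psi_0$ for a unique map $g:S^2\to\HH^*$. Hence $\cS/\R^*\simeq\text{Map}(S^2,SO(3))$. Dividing by $g(\infty)$ shows that $\cS/\HH^*\simeq\Omega^2S^3$. The theorem of Smale and Hirsch states that the map $\cI\to\cS/\R^*$ just described is a weak homotopy equivalence. The component $\bar a$ of a class $a$ is its image in $\pi_k(\cS/\HH^*)$.

\subsubsection{The Inverted Enneper Surface}\label{enneper}

Enneper's surface $\bX(w)$ has the spinor $(1,w)$. With $w=\varrho\,\text{e}^{i\vartheta}$, it is given by
\[
\xi:=X_1+iX_2=\bar w-\frac{w^3}{3}\:,\qquad X_3=\Re(w^2)\:.
\]
If $\vec N$ is its unit normal, then $|\partial_\varrho\bX|=1+\varrho^2$, and
\[
|\bX|^2=\varrho^2\Big(1+\frac{\varrho^2}{3}(1+\sin^22\vartheta)+\frac{\varrho^4}{9}\Big)\:,\qquad
\bX\cdot\vec N=\pm\,\frac{\varrho^2(1+\varrho^2/3)\cos2\vartheta}{1+\varrho^2}\:.
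\]
Let $\bp_*$ be the reflection of $\bX/|\bX|^2$ in the plane $\{x_2=0\}$, in the coordinate $z=1/w$.

The inversion sends $\vec\phi$ to $|\bX|^{-2}\big(\vec\phi-2|\bX|^{-2}(\bX\cdot\vec\phi)\bX\big)$. Moreover $\bX\cdot\vec\phi(u,v)=\xi u^2-\bar\xi v^2+2X_3uv$. Completing the squares, one finds that $\bp_*$ has the spinor
\[
\frac{w}{|\bX|^2}\,\big(\xi+X_3\,w\,,\;X_3-\bar\xi\,w\big)\:.
\]
The mean curvature of an inverted minimal surface is $\pm2\,\bX\cdot\vec N$. Therefore
\[
U_*\;=\;\pm\,\varrho^2\,(1+\varrho^2)\,\frac{\bX\cdot\vec N}{|\bX|^2}\:.
\]
Since $9|z|^6|\bX|^2=q$, these are the formulas (\ref{enn}). The sign of $U_*$ is fixed by the leading terms $\db u_*\sim9\bar z\cos2\varphi$ and $\bar v_*\sim3\bar z$. As $\psi_*$ is Lipschitz, it solves (\ref{dirac}) across the origin.

The formula for the mean curvature also says that $\bH=-2\,\bp_*^\perp/|\bp_*|^2$, so the right-hand side of (\ref{simon}) vanishes. The only zero of $\bp_*$ is the origin, and it has order $3$. The proof of Lemma \ref{density}-(ii) then gives $\cE(V_*)=4\pi(3-1)=8\pi$.

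\subsection{Local and weighted elliptic results}

The Cauchy transform $Tf(z):=\frac1\pi\int_\C\frac{f(w)}{z-w}\,dw$ satisfies $\db\,Tf=f$. If $|f|\le m$, the standard estimates (cf.\ \cite{Ve}) give
\be\label{T}
|Tf(z)|\lesssim\frac{\log(2+|z|)}{1+|z|}\:,\qquad|Tf(z)-Tf(z')|\lesssim|z-z'|\log\frac1{|z-z'|}\:,
\ee
the second one for $|z-z'|\le\frac12$.

The first lemma is Carleman's similarity principle. It plays here the part of the weighted expansions in the Appendix of \cite{BR}.

\begin{Lma}\label{carl}
Let $\psi\not\equiv0$ solve (\ref{dirac}) on a connected open set, with a bounded potential. In a coordinate centered at any point, $\psi=z^n\tilde\psi$, where $n\ge0$, $\tilde\psi(0)\ne0$, and $\tilde\psi\in W^{1,p}$ near the origin for all $p<\infty$.
\end{Lma}
\pf Since $|\db\psi|\lesssim|\psi|$, we may write $\db\psi=A\psi$ with a bounded measurable complex matrix $A$. On a small disk $B$, the equation $M=I+T(\mathbf 1_BAM)$ is solved by contraction in $C^0$. The solution is close to $I$, and it lies in $W^{1,p}(B)$ for all $p<\infty$. The map $M^{-1}\psi$ is holomorphic. So either $\psi$ vanishes on $B$, or it has the announced form. The first alternative is excluded by connectedness.\fin

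\begin{Lma}\label{cauchy}
Let $V\in L^\infty(S^2)$. A solution of (\ref{dirac}) on $\C$ which tends to $(1,0)$ at infinity satisfies $\psi=(1,0)+K_V\psi$. In particular,
\be\label{decay}
\psi\;=\;(1,0)+\text{O}\big(|z|^{-1}\log|z|\big)\:.
\ee
If $\cD-V$ is injective, there is exactly one such solution $\psi_V$. The injectivity is an open condition, and $\psi_V$ depends smoothly on $V$ in $L^\infty(\C)$ and in $W^{1,p}_{loc}$.
\end{Lma}
\pf The map $\psi-K_V\psi$ is entire and tends to $(1,0)$, so it is constant. Then (\ref{decay}) follows from (\ref{T}).

By (\ref{T}), $K_V$ is a compact real-linear operator on the bounded continuous maps, and it depends linearly and continuously on $V$. Suppose that $\psi=K_V\psi$. Then $\psi=\text{O}(|z|^{-1}\log|z|)$. Inserting this bound once more into the equation gives $\psi=\text{O}(|z|^{-1})$. Thus $\psi$ is a bounded spinor on $S^2$. It solves (\ref{dirac}) away from one point, and hence everywhere.

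If $\cD-V$ is injective, it follows that $I-K_V$ is injective, and hence invertible. The remaining assertions follow from the continuity of the eigenvalues, the smoothness of operator inversion, and interior $L^p$ estimates for $\db$.\fin

\begin{Lma}\label{smooth}
Let $t\mapsto V_t$ be a continuous loop of even potentials, based at $0$. Assume that $\cD-V_t$ is injective and that $\psi_{V_t}$ has no zero, for all $t$. Then for every $\eps>0$ there is a loop of symmetric $\vec\Gamma_t\in\cP$, based at $\bP$, with
\[
W(\vec\Gamma_t)\;\le\;\cE(V_t)+\eps\:,
\]
and such that the loops $\psi_{\vec\Gamma_t}$ and $\psi_{V_t}$ are homotopic in $\cN$.
\end{Lma}
\pf Let $\bp_t$ be given by (\ref{weier}) with the spinor $\psi_{V_t}$ and with $\bp_t(0)=\vec0$. It is a symmetric $W^{2,p}_{loc}$ immersion of energy $\cE(V_t)$. Put $\vec E_t:=\bp_t-\bP$.

We combine (\ref{decay}) with the bound $\db\psi_{V_t}=\text{O}(|z|^{-2})$ and interior estimates. On the annulus $\{R\le|z|\le2R\}$ we obtain, uniformly in $t$,
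\[
|\vec E_t|\lesssim\log^2R\:,\qquad|\nabla\vec E_t|+\|\nabla^2\vec E_t\|_{L^2}\lesssim\frac{\log R}{R}\:.
\]
Let $\chi$ be the cut-off function of Lemma \ref{insert}. For large $R$, the map $\bP+\chi(|z|/R)\,\vec E_t$ is then a symmetric immersion. Its energy is at most $\cE(V_t)+\text{O}(R^{-2}\log^4R)$, and its differential is uniformly close to that of $\bp_t$.

Next we convolve with a radial mollifier. This preserves $\bP$ and the symmetry. It perturbs the maps arbitrarily little in $W^{2,4}$, uniformly in $t$, and $W$ is continuous in that topology. The resulting spinors are uniformly close to $\psi_{V_t}/|\psi_{V_t}|$, so they are linearly homotopic to them in $\cN$. A dilation of source and target finally brings the perturbation inside the unit disk.\fin

\end{document}
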